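\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
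\DeclareMathOperator{\gr}{gr}

\title[Independence of $\ell$ for monodromy groups]{Independence of $\ell$ for the monodromy groups of points on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A number field point $y$ of a Shimura variety $\Sh_K(G,X)$ carries Galois representations $\rho_{y,\ell}$ with values in $G(\QQ_\ell)$. By work of Klevdal and Patrikis, their Frobenius conjugacy classes are rational and do not depend on $\ell$. We prove the corresponding statement for the whole image: the connected algebraic monodromy groups of the $\rho_{y,\ell}$ are reductive and lie in a single conjugacy class of subgroups of $G_\CC$. This holds for every Shimura variety, every point and every prime. In particular, Zariski density of the image and the Mumford--Tate conjecture for $y$ pass from one prime to all primes. In the Siegel case we obtain that the connected $\ell$-adic monodromy group of an abelian variety over a number field is, over $\CC$, independent of $\ell$.
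\end{abstract}

\maketitle

\section{Introduction}

The $\ell$-adic cohomology of a smooth projective variety over a number field determines, for each $\ell$, a connected algebraic group over $\QQ_\ell$: the identity component of the Zariski closure of the Galois image. The Mumford--Tate conjecture predicts that these groups all come from one group over $\QQ$, and hence that over $\CC$ they do not depend on $\ell$. This last prediction goes well beyond the compatibility of Frobenius elements. The set of Frobenius classes determines a maximal torus, but not the roots. Its Zariski closure does not distinguish $E_7$ from the subgroup $A_7$, nor the spin representation of $B_{a+b}$ from the tensor product of those of $B_a$ and $B_b$. Over function fields the prediction is a theorem of Chin \cite{Ch}, whose proof uses the Langlands correspondence.

We prove it over number fields for the representations that come from Shimura varieties. Let $(G,X)$ be a Shimura datum with $Z_G(\QQ)$ discrete in $Z_G(\A_f)$, let $K\subset G(\A_f)$ be neat, and let $y\in\Sh_K(G,X)(F)$ for a number field $F\subset\CC$. The tower of level structures gives representations
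\[
\rho_{y,\ell}\colon \mr{Gal}(\Qb/F)\to G(\QQ_\ell).
\]
Klevdal and Patrikis \cite{KP} proved, when the $\QQ$-simple factors of $G^{\mr{ad}}$ have real rank at least two, that the Frobenius classes in $G^{\mr{ad}}$ at almost all places are $\QQ$-rational and independent of $\ell$. Crystalline Frobenius was added in \cite{HKKP}, and Patrikis \cite{Pa} obtained the statement in $G$ itself, for all $(G,X)$.

Write $H_\ell$ for the identity component of the Zariski closure of the image of $\rho_{y,\ell}$, and $M\subset G$ for the Mumford--Tate group of $y$. After a conjugation we have $H_\ell\subset M_{\QQ_\ell}$, and the Mumford--Tate conjecture for $y$ asserts equality. The simplest case of our result settles a question left open at the end of \cite{KP}.

\begin{thm}\label{weak}
If $\rho_{y,\ell}$ has Zariski-dense image in $G$, or in $G^{\mr{ad}}$, for one prime $\ell$, then it does for every prime. If $H_\ell=M_{\QQ_\ell}$ for one prime $\ell$, then this holds for every prime.
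\end{thm}

For abelian varieties this is due to Larsen and Pink \cite{LP95}; see \cite{CK} for Shimura varieties of abelian type. Outside abelian type, Huryn and Zhang \cite{HZ} transport Zariski density from a suitable finite set of primes to a set of primes of density one. Theorem \ref{weak} is an immediate consequence of the main theorem, which assumes nothing about the size of the image.

\begin{thm}\label{main}
Let $(G,X)$, $K$ and $y$ be as above.
\begin{enumerate}
\item For any primes $\ell,\ell'$ and any embeddings of $\QQ_\ell$ and $\QQ_{\ell'}$ in $\CC$, the groups $H_{\ell,\CC}$ and $H_{\ell',\CC}$ are conjugate under $M(\CC)$.
\item Each $H_\ell$ is reductive and contains the connected centre of $M_{\QQ_\ell}$. Its image in each simple factor of $M^{\mr{ad}}_{\Qb_\ell}$ is a simple group contained in no proper parabolic subgroup.
\end{enumerate}
\end{thm}

Since the embeddings are arbitrary, the conjugacy class in (1) is stable under $\mr{Aut}(\CC)$. Thus it is $\QQ$-rational and independent of $\ell$, as the Frobenius classes are.

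\begin{cor}\label{av}
Let $A$ be an abelian variety of dimension $g$ over a number field.
\begin{enumerate}
\item The connected $\ell$-adic monodromy groups of $A$ are all conjugate in $\mr{GSp}_{2g}(\CC)$. Hence the dimensions of the spaces of Tate classes on the powers of $A_{\Qb}$ do not depend on $\ell$.
\item Suppose $\mr{End}(A_{\Qb})=\ZZ$. Then the Mumford--Tate conjecture holds for $A$, except possibly when $2g=m^r$ with $r$ odd and either $m=\binom{2k}{k}$ with $k\geq3$ odd, or $m=2^k$ with $k\geq5$ and $k\equiv1,2\pmod 4$.
\end{enumerate}
\end{cor}

\begin{rmk}
\begin{enumerate}
\item For abelian varieties, reductivity and the commutant are given by Faltings \cite{Fa}, the maximal torus by Serre \cite{Se}, and the centre by Vasiu \cite{Va} and Ullmo--Yafaev \cite{UY}. Larsen and Pink \cite{LP92} showed that, on a set of primes of density one, the dimension and Weyl group depend only on the Frobenius class of $\ell$ in a fixed number field. When $\mr{End}(A_{\Qb})=\ZZ$, Pink \cite{Pi98} proved independence of $\ell$ on a set of density one. To our knowledge Corollary \ref{av}(1) is new.
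\item Pink also proved Corollary \ref{av}(2) when $2g$ is not a perfect $r$-th power for any odd $r>1$.
\item We do not prove the Mumford--Tate conjecture. Remark \ref{limits} describes what is missing.
\end{enumerate}
\end{rmk}

Here is an outline of the proof. One may assume that $G$ is adjoint and that $y$ is Hodge generic. Compatibility provides a maximal torus $S$ common to all the $H_\ell$, generated by a Frobenius element at a place $v$. In \S\ref{abstract} we show that $S$ essentially determines $H_\ell$ once three conditions hold in each simple factor of $G$. One comes from Hodge--Tate theory. Another says that $H_\ell$ lies in no proper parabolic; we prove it by Faltings's height argument, with $p$-adic metrics like those of \cite{PST}.

The third condition is the main point: no nontrivial connected normal subgroup $N$ of $H_\ell$ lies in a proper reductive subgroup $R$ containing the centralizer of $S$. Suppose that one does. We embed $y$ in the Shimura variety obtained by base change to a large totally real field $L$, and translate it by $N(L_\lambda)$ for one place $\lambda\mid\ell$. Because $N$ is normal, these translates form a Galois-stable set. Because $R$ contains the centralizer of Frobenius, they are all $v$-adically near one special subvariety $Z$. In level $\ell^n$ the degree of $Z$ is exponentially smaller than that of the ambient variety. The pigeonhole principle therefore gives a modular form of weight $O(n)$ and height $O(n^2)$ whose $v$-adic size at the translates is at most $e^{-cn^3}$. The product formula makes it vanish at exponentially many of them, and a zero estimate gives a contradiction.

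Sections vanishing to high order on covers of large degree are used for weak Lefschetz theorems in \cite{NR}; see \cite{BC} for arithmetic analogues of those theorems. Xie and Yang \cite{XY} recently reproved Faltings's theorem by exploiting Galois-stable sets of torsion points whose reductions lie in a proper subvariety. Our zero estimate adapts arguments of Edixhoven and Yafaev \cite{EY}. To construct $Z$ we need a special point in the isogeny class of the reduction of $y$. In Hodge type such points were found by Kisin \cite{Ki}, and general results of Lee and Madapusi are announced in \cite{MY}. We prove the case that we use.

\subsection{Notation}
We write $\Gamma_F=\mr{Gal}(\Qb/F)$, and $Z_G(S)$ for a centralizer. A simple group may have a finite centre. A cocharacter of an adjoint group is \emph{minuscule} if it is nontrivial and has weights in $\{-1,0,1\}$ on the Lie algebra. A semisimple subgroup of $\mr{PGL}(V)$ acts on $V$ through its simply connected cover, and its cocharacters have rational weights on $V$ with sum zero. The letters $c$ and $C$ denote positive constants, which may change from line to line but never depend on the parameter $n$.

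\section{Abstract arguments: maximal tori and orders of vanishing}\label{abstract}

Groups in this section are over an algebraically closed field of characteristic zero.

\begin{defn}
Let $\bG$ be a simple adjoint group. A connected closed subgroup $H\subset\bG$, with maximal torus $S$, is \emph{large} if:
\begin{enumerate}[(L1)]
\item $H$ lies in no proper parabolic subgroup of $\bG$;
\item some cocharacter $\mu$ of $S$ is minuscule in $\bG$;
\item no nontrivial connected normal subgroup of $H$ lies in a proper connected reductive subgroup of $\bG$ containing $Z_{\bG}(S)$.
\end{enumerate}
\end{defn}

If a simple group has an irreducible representation on which some rational cocharacter has exactly two weights, then by \cite[1.3.9]{De79} the pair is one of
\begin{equation}\label{list}
(A_n,\wedge^k\mr{std}),\quad (B_n,\mr{spin}),\quad (C_n,\mr{std}),\quad (D_n,\mr{std}),\quad (D_n,\text{half-spin}).
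\end{equation}
In each case the weights are nonzero, have multiplicity one, and form one Weyl orbit.

\begin{prop}\label{classify}
A large subgroup $H\subset\bG$ is simple. Moreover, one of the following holds.
\begin{enumerate}[(a)]
\item $\bG$ is $\mr{PGL}(V)$, $\mr{PSp}(V)$ or $\mr{PSO}(V)$, the cocharacter $\mu$ has two weights on $V$, and $(H,V)$ is in \eqref{list}.
\item $\bG=\mr{PSO}(V)$ and $\mu$ has weights $1,0,\dots,0,-1$ on $V$. Either $H=\bG$, or $\dim V$ is even and $H$ is the special orthogonal group of a nondegenerate hyperplane.
\item $\bG$ has type $E_6$ or $E_7$, and $H=\bG$.
\end{enumerate}
\end{prop}

\begin{proof}
By (L1) and the Borel--Tits theorem, $H$ is reductive. Its centralizer is then reductive and contains no nontrivial torus, so it is finite. Thus $H$ is semisimple and has no invariants in $\Lie\bG$. If $H$ had distinct simple factors $N$ and $N'$, then $N$ would lie in the centralizer of $(S\cap N')^\circ$, contrary to (L3). So $H$ is simple. The classification of minuscule cocharacters shows that $(\bG,\mu)$ is of one of the three kinds listed.

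(a) For $\mr{PGL}(V)$, (L1) says that $V$ is irreducible. In the other cases it says that $V$ is an orthogonal sum of pairwise non-isomorphic irreducible representations $V_j$. On each $V_j$ the weights of $\mu$ are $\pm\frac12$, with equal multiplicities. So $V_j$ has even dimension and occurs in \eqref{list}. The weights of $S$ on $V$ are therefore distinct, and $Z_{\bG}(S)$ lies in the image of $\prod\mr{Sp}(V_j)$ or $\prod\mr{SO}(V_j)$. By (L3) there is only one summand.

(b) On each nontrivial constituent of $V$, the cocharacter $\mu$ is nontrivial and its weights have sum zero. So $V=V'\oplus V^H$ with $V'$ irreducible, and $\dim V^H\leq1$ because the centralizer is finite. Write $V'=\langle u\rangle\oplus V_0\oplus\langle w\rangle$ according to the weights $1,0,-1$. The weight $-1$ part of $\Lie H$ is $w\wedge B$ for a subspace $B\subset V_0$. The submodule generated by $u$ lies in $\langle u\rangle+B+\langle w\rangle$, so $B=V_0$. Likewise $\Lie H$ contains $u\wedge V_0$, and these two spaces generate $\mf{so}(V')$. If $\dim V$ is odd, then $H$ has maximal rank, and (L3) gives $H=\bG$.

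(c) First, $H$ does not have type $A_1$ or $A_2$. For those types the adjoint representation is the only nontrivial irreducible one with $\mu$-weights in $\{-1,0,1\}$. We would get $\dim\bG=3e$ or $4e$, where $e$ is the dimension of the weight one space of $\Lie\bG$. But $(\dim\bG,e)$ is $(78,16)$ or $(133,27)$.

Suppose $H$ lies in a maximal proper connected subgroup $Q$, which is semisimple by (L1). As $H$ has finite centralizer, it projects nontrivially to each simple factor of $Q$. So each factor has a minuscule cocharacter, and none has type $A_1$ or $A_2$. In Dynkin's list of maximal subgroups \cite{Dy}, only $C_4\subset E_6$ and $A_7\subset E_7$ remain. The first would make $\mu$ conjugate to $-\mu$, which is false in $E_6$. In the second, $\Lie\bG=\mf{sl}_8\oplus\wedge^4$ forces $\mu$ to have multiplicities $(2,6)$ on the $8$-dimensional representation. This representation is irreducible under $H$ by (L1). Its only occurrence in \eqref{list} that is not self-dual has $H=Q$, and this contradicts (L3).
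\end{proof}

\begin{prop}\label{conjugate}
Let $H$ and $H'$ be connected subgroups of a product $\prod\bG_i$ of simple adjoint groups, with a common maximal torus $S$. Suppose that their images $H_i,H_i'\subset\bG_i$ are large for all $i$. When $\bG_i=\mr{PGL}(V)$ with $\dim V>2$, suppose also that neither image is $\mr{PSp}(V)$. Then $H$ and $H'$ are conjugate.
\end{prop}

\begin{proof}
Let $S_i$ be the image of $S$ in $\bG_i$. We first show that $H_i$ and $H'_i$ have the same roots in $X^\bullet(S_i)$. The same $\mu$ serves for both groups, so they fall under the same case of Proposition \ref{classify}. In cases (b) and (c), the rank decides whether the subgroup is all of $\bG_i$. If it is not, its roots are read off from the weights of $V$.

In case (a), the quadratic form $\sum\chi^2$, summed over the weights of $V$, defines a metric invariant under both Weyl groups. Let $\Psi$ be the set of shortest nonzero differences of weights. By inspection of \eqref{list}, $\Psi$ is the set of short roots. If $\Psi$ is reducible, the pair is $(B_n,\mr{spin})$, and the long roots are the sums of two orthogonal elements of $\Psi$. If $\Psi$ is irreducible, it is the whole root system unless the pair is $(C_n,\mr{std})$ with $n\geq3$. So the root systems can differ only if one group is $\mr{PSp}(V)$ and the other is $\mr{PSO}(V)$. An irreducible representation cannot preserve forms of both signs, so this requires $\bG_i=\mr{PGL}(V)$, which we have excluded.

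The groups $H$ and $H'$ are semisimple, and their roots are the pullbacks of those of the $H_i$ and $H_i'$. Hence there is an isomorphism $\theta\colon H\to H'$ that is the identity on $S$. It remains to see that $\mr{pr}_i$ and $\mr{pr}_i\circ\theta$ are conjugate maps $H\to\bG_i$. If $H_i=\bG_i$, they differ by an automorphism fixing a maximal torus pointwise, which is inner. Otherwise they give isomorphic representations on $V$. In case (a) an intertwiner is diagonal in a weight basis and scales the form, if there is one, so it defines an element of $\bG_i$. In case (b) we may take the intertwiner in $\mr{O}(V)$, and correct its determinant by the reflection in the fixed line.
\end{proof}

The next lemma, an estimate of Izumi type, will carry vanishing from one point of a special fibre to another. At a point $z$ of a regular scheme, $\ord_z$ denotes the order with respect to the maximal ideal.

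\begin{lem}\label{izumi}
Let $\mc O$ be a complete discrete valuation ring with residue field $\Fb$, let $\mc Y$ be a smooth separated $\mc O$-scheme, and let $\mc L$ be a line bundle on $\mc Y$. Let $\phi\colon E\to\mc Y$ be an $\mc O$-morphism from a smooth projective connected curve over $\Fb$. There is a constant $B$ with the following property. For every finite \'etale $\mc Y'\to\mc Y$, every lift $\phi'$ of $\phi$, every $k\geq0$, every $s\in H^0(\mc Y',\mc L^k)$ and all $e,e'\in E(\Fb)$,
\[
\ord_{\phi'(e)}s\leq B\,(\ord_{\phi'(e')}s+k).
\]
\end{lem}

\begin{proof}
Use $\phi'$ and a projective embedding to realize $E$ as a closed subscheme of $\mc Y'\times\mathbb P^N_{\mc O}$, with ideal $\mc J$. Pulling back $s$ does not change its orders. The conormal bundle $\mc N=\mc J/\mc J^2$ does not depend on $\mc Y'$. Embed it in a sum of copies of a line bundle of some degree $d\geq0$.

We may assume that $s$ is not zero near $E$. Let $a$ be the largest integer with $s\in\mc J^a\mc L^k$ near $E$, so that $a\leq\ord_{\phi'(e')}s$. Then $s$ defines a nonzero section of $\mr{Sym}^a\mc N\otimes\phi^*\mc L^k$. This section vanishes at $e$ to order at least $\ord_{\phi'(e)}s-a$, and to order at most $ad+k\deg\phi^*\mc L$.
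\end{proof}

\section{Monodromy groups on Shimura varieties}

\subsection{The canonical representations}
Let $\Sh=\varprojlim_K\Sh_K(G,X)$. Lift $y$ to a point of $\Sh(\Qb)$, again called $y$. Then $\rho_y\colon\Gamma_F\to K$ is defined by $\sigma(y)=y\cdot\rho_y(\sigma)$. The groups $H_\ell$ are functorial in the Shimura datum and are unchanged when $F$ is enlarged, which we will do freely.

\textbf{Until \S\ref{end} we assume that $G$ is adjoint and that $y$ is Hodge generic}, that is, $M=G$. We use two known results.

\begin{thm}[{\cite{KP}, \cite{HKKP}, \cite[Theorem 1.1, Corollary 1.2]{Pa}}]\label{compat}
After inverting an integer, $\Sh_K$ has a smooth integral model $\mc S$ such that the $q$-adic local system extends to $\mc S[1/q]$ for every prime $q$. At a closed point of characteristic $p$, the $p$-adic local system is crystalline. The linearized crystalline Frobenius and the $q$-adic Frobenius elements for $q\neq p$ all define the same $\QQ$-rational semisimple conjugacy class of $G$.
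\end{thm}

For large $p$ the geometric monodromy on each component of the special fibre is Zariski-dense, by tame specialization as in \cite[\S2]{KP}. The local system $\Lie G\otimes\Qb_q$ has rational traces and is a sum of irreducible self-dual ones. By \cite[1.5.1]{De80} it is pure of weight zero.

\begin{thm}[{\cite{DLLZ}, \cite[Theorem 4.4.40]{BP}}]\label{HT}
Fix a prime $q$ and an embedding $\Qb\to\CC_q$. The Hodge--Tate period map attaches to $Q\in\Sh(\CC_q)$ the nilradical $\mf u(Q)$ of a parabolic subalgebra of $\Lie G\otimes\CC_q$, with $\mf u(Qg)=\Ad(g_q)^{-1}\mf u(Q)$ for $g\in G(\A_f)$. The canonical bundle is Hecke-equivariantly isomorphic to $\det\mf u$, up to a Tate twist. At each finite level away from $q$, the map and the isomorphism extend over the limit in $K_q$ of the toroidal compactifications.

If $Q$ is algebraic, then $\rho_{Q,q}$ is Hodge--Tate at the given place. Its Hodge--Tate cocharacter, with a suitable sign convention, lies in the class $\mu_X$ defined by $X$, and $\mf u(Q)$ is an extreme weight space of this cocharacter.
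\end{thm}

From now until \S\ref{end} we also take $G$ to be $\QQ$-simple. Then $G=\Res_{F_0/\QQ}G^s$, with $F_0$ totally real and $G^s$ absolutely simple. Fix $\ell$ and an embedding $F_0\to\Qb_\ell$. Let $\bG=G^s_{\Qb_\ell}$, and let $H\subset\bG$ be the image of $H_\ell$. Our goal is to prove that $H$ is large.

Hodge--Tate cocharacters factor through $H_\ell$. As the embedding $\Qb\to\CC_\ell$ varies, they run through all Galois conjugates of $\mu_X$, and one of these is nontrivial in $\bG$. So (L2) holds.

\subsection{A Hecke tower and its heights}\label{tower}
Let $L/F_0$ be a finite totally real extension with an $F_0$-embedding into $\Qb_\ell$. Let $\lambda$ be the resulting place, and assume that $G^s$ splits over $L_\lambda$. Put $G_L=\Res_{L/\QQ}(G^s\otimes L)$. The diagonal map $\iota\colon G\to G_L$ is a morphism of Shimura data.

Let $\mc G\subset G^s(L_\lambda)$ be the image of the $L_\lambda$-points of the simply connected cover. It is open and normal. Fix an $\mc O_{L_\lambda}$-lattice $\Lambda$ in $\Lie G^s\otimes L_\lambda$, and set
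\[
|g|=\min\{m\geq0:\ell^m\Ad(g^{\pm1})\Lambda\subset\Lambda\},\qquad
K(n)=\{g\in\mc G:\Ad(g)\equiv1\bmod\ell^n\}.
\]
The function $|\cdot|$ is subadditive and $K(2)$-bi-invariant, and $g^{-1}K(n+2|g|)g\subset K(n)$. By the Cartan decomposition there is a compact symmetric $K(2)$-bi-invariant set $\Omega\ni1$ such that each $g\in\mc G$ is a product of at most $C(|g|+1)$ elements of $\Omega$.

Choose a level $K^\lambda$ for $G_L$ away from $\lambda$, small enough at one auxiliary prime that all levels below are neat. Let $P$ be the image of $y$ in $\Sh(G_L)/K^\lambda$, and let $Y_\infty$ be its geometrically connected component. By strong approximation, $\mc G$ preserves every component, and so there are finitely many components. Put $Y_n=Y_\infty/K(n)$, $Y=Y_2$ and $D=\dim Y$. After enlarging $F$, the tower is defined over $F$, and $\Gamma_F$ acts on $P$ through a compact group
\[
U\subset K(2)\cap H(\Qb_\ell).
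\]
As an $\ell$-adic Lie group, $U$ has dimension at most $\dim G$, whatever $L$ is.

The Baily--Borel compactifications $\overline Y_n$ are normal and projective over $F$. The canonical bundles extend to ample line bundles on them, compatibly with the finite Hecke maps \cite{Pi90}. Let $\omega$ be a power that is very ample on $\overline Y$, with a basis of sections $f_0,\dots,f_b$. For a place $w$ of $F$ and a section $s$ of $\omega^k$ at any level, put
\[
\|s(Q)\|_w=|s(Q)|_w\big/\max_i|f_i(Q)|_w^k,
\]
and let $\|s\|_w$ be the supremum over $Q$. Let $h$ be the Weil height on $\overline Y$ defined by the $f_i$. We write $(gs)(Q)=s(Qg)$.

\begin{lem}\label{distortion}
There is a finite set $\Sigma$ of places of $F$, containing the infinite places, with the following property. For $g\in\mc G$, the isomorphism $\omega_Q\to\omega_{Qg}$ is an isometry at $w\notin\Sigma$, and changes $\log\|\cdot\|_w$ by at most $C(|g|+1)$ at $w\in\Sigma$. In particular $h(Pg)\leq C(|g|+1)$.
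\end{lem}

\begin{proof}
The set $\Omega$ consists of finitely many cosets of $K(2)$, and $K(2)$ acts by isometries. For $g\in\Omega$, the families $(f_i)$ and $(gf_i)$ generate the same line bundle on a projective variety $\overline Y_n$. The metrics they define agree at almost all places and have bounded ratio at the rest. Now write any $g$ as a word in $\Omega$.
\end{proof}

\begin{prop}\label{L1}
$H$ satisfies \textup{(L1)}.
\end{prop}

\begin{proof}
Suppose $H$ lies in a proper parabolic, and take $L$ such that this parabolic is defined over $L_\lambda$. It is the stabilizer of the increasing filtration by weights of a nontrivial cocharacter $\nu$, and we may assume $t=\nu(\ell)\in\mc G$. After enlarging $F$ we have $t^{-n}Ut^n\subset K(2)$ for all $n\geq0$. So the image $Q_n$ of $Pt^n$ in $Y$ is $F$-rational. An element of $G_L(\QQ)$ fixing the Hodge structure of $P$ centralizes $\iota(G)$, and hence is trivial. Therefore the $Q_n$ are distinct. We will show that their heights are bounded.

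Take a nonzero $F$-rational vector $e$ in $\omega$ at $Q_0$, and transport it by $t^n$ to a vector $e_n$ at $Q_n$. Up to normalization, $h(Q_n)$ is $-\sum_w[F_w:\QQ_w]\log\|e_n\|_w$. The terms with $w\notin\Sigma$ do not depend on $n$. At the places in $\Sigma$ we change the metric.

At an infinite place, the conjugate of the tower is again a tower of Shimura varieties \cite{Mi}, and we use the invariant metric. It has logarithmic singularities at the boundary \cite{Mu}, so the new height still has the Northcott property \cite[\S3]{Fa}. These terms now do not depend on $n$.

At a finite place $w\mid q$, we use the metric that Theorem \ref{HT}, applied to $G_L$, derives from a lattice in $\Lie G_L\otimes\QQ_q$ stable under the level. The toroidal tower is quasi-compact, so this changes the height by a bounded amount. If $q\neq\ell$, the new metric is $\mc G$-invariant, and again the term does not depend on $n$.

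Let $w\mid\ell$. The increasing filtration of $\mf g=\Lie G_L\otimes\QQ_\ell$ by $\nu$-weights is Galois-stable. Let $a_{i,w}$ be the dimension of $\gr_i\mf u(P)$. The largest $\nu$-weight occurring in a generator of $\det\mf u(P)$ is $a_w=\sum_i i\,a_{i,w}$. Hence
\[
\log\|e_n\|_w=\kappa\, n\,a_w+O(1),
\]
with $\kappa$ independent of $w$. Now $a_{i,w}$ is the multiplicity of one of the Hodge--Tate weights $\pm1$ in $\gr_i\mf g$. By the Killing form, the other has multiplicity $a_{-i,w}$. Up to a sign independent of $w$, the character $\chi=\bigotimes_i\det(\gr_i\mf g)^{\otimes i}$ therefore has Hodge--Tate weight $2a_w$ at $w$.

The determinant of the induction of $\chi$ to $\Gamma_\QQ$ is a Hodge--Tate character. So it is a finite order twist of the power of the cyclotomic character with exponent $\pm2\sum_{w\mid\ell}[F_w:\QQ_\ell]a_w$. Since $\mf g$ is pure of weight zero, this exponent vanishes. Thus the heights of the $Q_n$ are bounded, contrary to the Northcott property.
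\end{proof}

\begin{rmk}\label{tori}
Apply Proposition \ref{L1} to all primes and all simple factors. It shows that for any adjoint $G$, not necessarily $\QQ$-simple, and any Hodge generic $y$, every $H_q$ is semisimple. The theory of semisimple compatible systems now applies to $\Lie G$.

By Serre \cite{Se}, the rank of $H_q$ is independent of $q$, and after one finite extension of $F$ every $\rho_{y,q}$ takes values in $H_q$. The Frobenius eigenvalues at a place $v\mid p$ of degree one have absolute value one and are units away from $p$. Their $p$-adic valuations are bounded, by the crystalline part of Theorem \ref{compat}. So Serre's theorem on Frobenius tori applies: for $v$ in a set of density one and every $q\neq p$, a power of $\rho_{y,q}(\mr{Frob}_v)$ generates a Zariski-dense subgroup of a maximal torus of $H_q$. Finally, $H_q$ is unramified, and so quasi-split, for $q$ in a set of density one \cite[Proposition 8.9]{LP92}.
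\end{rmk}

\subsection{Integral models and shtukas}
Let $p$ be a sufficiently large prime, so that $K=K_pK^p$ with $K_p$ hyperspecial. Fix an embedding $\Qb\to\Qb_p$, and let $\mu$ be the class $\mu_X^{\pm1}$, with the sign chosen so that the isocrystals on $\mc S$ lie in $B(G,\mu)$. Over a perfect scheme of characteristic $p$, a shtuka is a $G$-torsor over the Witt vectors with a Frobenius structure of type $\mu$. Inverting $p$ gives a $G$-isocrystal.

For $[b]\in B(G,\mu)$, let $\mc M^{\mr{int}}$ be the moduli space of shtukas framed by $b$ \cite[Lecture 25]{SW}. The automorphism group $J$ of the isocrystal $b$ acts on it. Its reduced special fibre is the affine Deligne--Lusztig variety $\mc X$, and its generic fibre is the local Shimura variety $\mc M$. We use the following facts.

\begin{enumerate}[(M1)]
\item The prime-to-$p$ tower extends to a pro-\'etale $K^p$-torsor $\mc S_\infty\to\mc S$ with an action of $G(\A_f^p)$. A closed curve in the special fibre that is not proper has infinite $q$-adic geometric monodromy for $q\neq p$. See \cite{BST}. The last assertion follows from Abhyankar's lemma on a spread-out toroidal compactification, where a positive combination of the boundary monodromy logarithms is never zero.
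\item The model is canonical in the sense of Pappas and Rapoport \cite[\S4.2]{PR}; for general $(G,X)$ this is due to Madapusi and Youcis \cite{MY}. Thus $\mc S_\infty$ carries a Hecke-equivariant shtuka $\mc P$, whose isocrystal at a closed point is the crystalline realization of any lift. For $z\in\mc S(\Fb)$ and $\xi\in\mc X(\Fb)$, an isomorphism $\mc P_z\cong\mc P_\xi$ extends uniquely to an isomorphism between the completions of $\mc S$ at $z$ and of $\mc M^{\mr{int}}$ at $\xi$, as v-sheaves with shtukas.
\item $\mc X$ is locally perfectly of finite type, with projective irreducible components \cite{HV}. Each quasi-compact subset is fixed pointwise by an open subgroup of $J$. The specialization map $\mc M\to\mc X$ is continuous \cite{Gl}. The period map makes $\mc M$ the covering space of lattices over the admissible locus of the flag variety \cite{SW}, whose classical points are the weakly admissible filtrations. That locus is geometrically connected \cite{GL}, so each connected component of $\mc M$ maps onto it.
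\end{enumerate}

\subsection{Construction of a special point}

\begin{prop}\label{special}
There are a prime $p\neq\ell$, an embedding $\Qb\to\Qb_p$, a maximal $\QQ$-torus $T\subset G$ and a special point $y_0=[x_0,a]\in\Sh(\Qb)$, with $x_0$ factoring through $T_\RR$, such that:
\begin{enumerate}
\item $a_\ell^{-1}Ta_\ell$ contains a maximal torus of $H_\ell$;
\item $y$ and $y_0$ reduce to points of $\mc S_\infty(\Fb)$ that are joined by a finite chain of smooth projective curves mapping to $\mc S_\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By Remark \ref{tori}, after enlarging $F$ we can choose a place $v$ of good reduction, above a large prime $p$, such that $H_p$ is quasi-split and the Frobenius tori $S_q\subset H_q$ at $v$ are maximal for $q\neq p$. Let $z\in\mc S_\infty(\Fb)$ be the reduction of $y$, and write $\mr{Frob}_v(z)=z\pi$ with $\pi\in K^p$.

\emph{Step 1: a period.} The crystalline representation $\rho_{y,p}$ at $v$ takes values in $H_p$. It gives $b\in H_p(\breve\QQ_p)$, with $[b]\in B(H_p,\mu')$ for a cocharacter $\mu'$ of $H_p$ in the class $\mu$ \cite{Wi}. The crystalline Frobenius $\pi_p$ lies in the automorphism group of this $H_p$-isocrystal. By Theorem \ref{compat} and the equality of ranks, a power of $\pi_p$ generates a maximal torus $S_p$ of that group. Since $H_p$ is quasi-split and $\mu'$ is minuscule, \cite[Corollary 1.1.17]{KMS} gives a cocharacter of $S_p$, conjugate to $\mu'$, whose Galois average is the Newton cocharacter of $b$.

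The filtration $\mc F$ defined by this cocharacter is weakly admissible. Indeed, in any representation the Harder--Narasimhan filtration is $S_p$-stable. In an $S_p$-stable subisocrystal, Galois conjugate characters have equal multiplicities, so the Hodge and Newton degrees agree. By construction, $\mc F$ is fixed by every element of $J$ that commutes with a power of $\pi_p$.

The shtuka at $z$ defines a point $\xi_0\in\mc X(\Fb)$. By (M3) there is a classical point $m\in\mc M$ with period $\mc F$ whose specialization $\xi_1$ is joined to $\xi_0$ by a chain of projective curves in $\mc X$.

\emph{Step 2: an automorphism.} Choose a prime $q\neq p$ at which $G$ and $S_q$ split. Take a regular cocharacter of a split maximal torus containing $S_q$, and let $t$ be its value at $q$. Fix a lattice in $\Lie G\otimes\QQ_q$ spanned by eigenvectors of $t$. Let $K'\subset K^p$ be an open subgroup acting trivially on this lattice modulo $q$. A power of $\pi$ lies in $K'$ and commutes with $t$, so at level $K'$ all the points $zt^i$ are defined over one finite field. Two of them coincide. Thus $z$ is fixed by some
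\[
\gamma=t^i\kappa t^{-j},\qquad i>j,\quad\kappa\in K'.
\]
The operators $\Ad(\kappa_qt^{i-j})$ and $\Ad(t^{i-j})$ have the same Newton polygon. So every positive power of $\gamma_q$ is regular semisimple.

The element $\gamma$ induces an automorphism of $\mc P_z$, that is, an element $\gamma_p\in J$ fixing $\xi_0$. This automorphism is defined over a finite field, so it commutes with a power of $\pi_p$ and fixes $\mc F$. It lies in a compact subgroup of $J$, and the fibre of $\mc M$ over $\mc F$ is discrete. After replacing $\gamma$ by a power, $\gamma_p$ therefore fixes $m$, and it fixes the chain from $\xi_0$ to $\xi_1$ pointwise.

\emph{Step 3: following the chain.} Call $z'\in\mc S_\infty(\Fb)$ a \emph{match} for $\xi\in\mc X(\Fb)$ if $\gamma$ fixes $z'$ and some isomorphism $\mc P_{z'}\cong\mc P_\xi$ carries $\gamma$ to $\gamma_p$. Suppose that $z'$ is a match for a point $\xi$ on a curve $E$ of the chain. We claim that every point of $E$ has a match joined to $z'$ by a projective curve.

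Let $V$ be the completed perfection of $\Fb[[u]]$, and parametrize a branch of $E$ at $\xi$ by $V$. The isomorphism of completions in (M2) is equivariant, by uniqueness. It carries the branch to a map $\phi\colon\mr{Spec}\,V\to\mc S_\infty$ fixed by $\gamma$. The two shtukas over $\mr{Spd}\,V$ are isomorphic. Since $V$ is the ring of functions on $\mr{Spd}\,V$, they are also isomorphic over the Witt vectors of $V$.

Let $\Delta\subset K^p$ be the stabilizer of the Zariski closure of the image of $\phi$. It is the geometric monodromy group on the normalization of the corresponding subvariety of $\mc S_{\Fb}$. The $\Delta$-conjugates of $\gamma$ fix $z'$, whose stabilizer is discrete because $K^p$ acts freely. So an open subgroup of $\Delta$ commutes with $\gamma$, and the $q$-component of $\Delta$ is virtually abelian. On a normal variety, a pure lisse sheaf is geometrically semisimple and has semisimple connected geometric monodromy group \cite[3.4.12]{De80}. So this $q$-component is finite. On the cover that trivializes it, the Frobenius traces are those of a geometrically constant sheaf. By compatibility and geometric semisimplicity, the monodromy at every prime other than $p$ is trivial on that cover. Hence $\Delta$ is finite.

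The normalization $W$ of the closure of the image of $\phi$ in $\mc S_\infty$ is therefore of finite type, and it is proper by (M1). At each of its closed points, sufficiently divisible powers of Frobenius act by the corresponding powers of one fixed element of $K^p$. By Theorem \ref{compat} the Newton point is constant on $W$, so all geometric fibres of the isocrystal are isomorphic to $b$.

By \cite[Theorem I.2.1]{FS}, the framings of this isocrystal form a pro-\'etale $J$-torsor over the perfection of $W$. Since $W$ is normal, a connected component $\widetilde W$ of the torsor is profinite over it. Take the component containing the framing at $z'$ given by $\xi$. We get a map $\psi\colon\widetilde W\to\mc X$. Its image is quasi-compact, so by (M3) it factors through the perfection of a finite cover of $W$. In particular the image is closed.

The map $\phi$ lifts to $\widetilde W$, and $\psi\circ\phi$ is the given branch of $E$, because two framings over $V$ that agree at the closed point are equal. So the image of $\psi$ contains $E$. In the framing over the connected scheme $\widetilde W$, the automorphism induced by $\gamma$ is constant, equal to $\gamma_p$. Thus every point of $E$ has a match in the image of $W$. Any two points of $W$ lie on an irreducible curve, and the claim follows.

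\emph{Step 4: conclusion.} Starting from $(z,\xi_0)$, we reach a match $z_0$ for $\xi_1$. By (M2), the point $m$ gives a lift $y_0$ of $z_0$ to characteristic zero that is fixed by $\gamma$. Choose any level structure at $p$, and write $y_0=[x_0,a]$ over $\CC$. Then $x_0$ is fixed by an element of $G(\QQ)$ that is conjugate to $\gamma_q$ over $\QQ_q$. So $x_0$ factors through the connected centralizer $T$ of that element, which is a maximal torus. In particular $y_0$ is special, hence algebraic, and (2) holds.

The curves of the chain lift to $\mc S_\infty$, so sufficiently divisible powers of Frobenius act on $z$ and on $z_0$ by the same powers of $\pi$. By the reciprocity law for $y_0$, these lie in $a^{-1}T(\A_f^p)a$. Hence $S_\ell\subset a_\ell^{-1}Ta_\ell$, which is (1).
\end{proof}

\subsection{A zero estimate}
We return to the tower of \S\ref{tower}, and impose a condition on $L$:
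\begin{itemize}
\item[$(*)$] $L$ is a quadratic extension of a field $L_1\supset F_0$ that contains every proper subfield of $L$, and the place of $L_1$ below $\lambda$ splits in $L$.
\end{itemize}
Any totally real $L_1\supset F_0$ embedded in $\Qb_\ell$ has such an extension. Take an odd prime $q\neq\ell$ that splits completely in $L_1$. Let $L=L_1(\sqrt\alpha)$, where $\alpha$ is totally positive, is a square at the given $\ell$-adic place, is a uniformizer at one place above $q$, and is a unit at the other places above $q$. A subfield $L'\not\subset L_1$ satisfies $L'L_1=L$, so it has a place ramified over $q$. Only one place of $L$ is ramified over $q$, and its completion has degree two over $\QQ_q$. This forces $[L:L']=1$.

\begin{lem}\label{stabilizer}
Assume $(*)$. Let $W\subsetneq Y_{\infty,\CC}$ be an irreducible closed subset that meets $P\mc G$. Then its stabilizer $\Delta\subset\mc G$ is compact.
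\end{lem}

\begin{proof}
The group $\Delta$ is closed; suppose it is unbounded. Choose an irreducible analytic subvariety $\mc W$ of the symmetric domain and an element $a\in G_L(\A_f)$ such that $[\mc W,a]$ is Zariski-dense in $W$ and has the same image in $Y$. After a translation by $G_L(\QQ)$, we may assume that $\mc W$ contains the Hodge structure of $P$. Its generic Mumford--Tate group $M_W$ then contains $\iota(G)$. So $\Lie M_W$ is a $\Lie G$-submodule and a subalgebra of $\Lie G^s\otimes_{F_0}L$. It therefore equals $\Lie G^s\otimes_{F_0}L'$ for an intermediate field $L'$.

For $g\in\Delta$, the sets $[\mc W,ag]$ and $[\mc W,a]$ have the same image in $Y$. Since $G^s(L)$ is countable, some $r\in G^s(L)$ satisfies $r\mc W=\mc W$ and $rag\in aK^\lambda K(2)$. As $g$ varies, these elements $r$ are unbounded at $\lambda$ and bounded at every other finite place. They normalize $M_W$, so they lie in $G^s(L')$. An element of $G^s(L_1)$ has the same size at $\lambda$ as at the conjugate place. So $(*)$ gives $L'=L$ and $M_W=G_L$.

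If $W$ were a point, the elements $r$ would centralize $G_L$ and be trivial. So $\dim W>0$. The connected algebraic monodromy group of the smooth locus of its image in $Y$ is then a nontrivial normal $\QQ$-subgroup of $G_L$ \cite{An}, and so equals $G_L$. Conjugation by $a_\lambda$ carries the monodromy group into $\Delta\cap K(2)$. Hence $\Lie\Delta$ is a nonzero ideal of the simple $\QQ_\ell$-Lie algebra $\Lie\mc G$, and $\Delta$ is open. An unbounded open subgroup of $\mc G$ is all of $\mc G$ \cite{Pr}. By strong approximation, every $\mc G$-orbit has dense image in $Y(\CC)$. This contradicts $W\neq Y_{\infty,\CC}$.
\end{proof}

Let $N$ be a nontrivial split semisimple subgroup of $G^s_{L_\lambda}$, and put
\[
B_m=\{g\in N(L_\lambda)\cap\mc G:|g|\leq m\}.
\]
Then $B_mB_{m'}\subset B_{m+m'}$. Using a root subgroup, we see that $B_m$ meets at least $\ell^{cm}$ cosets of $K(2)$ when $m$ is large.

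\begin{prop}\label{zero}
Assume $(*)$. There is an integer $A$ such that, for all large $n$, no nonzero section $s$ of $\omega^k$ on $\overline Y_n$ with $k\leq n^2$ vanishes on $PB_{An}$.
\end{prop}

\begin{proof}
Let $A=\alpha^D$, where $\alpha$ is a large integer chosen below. Put $m=An$, and suppose that $s$ vanishes on $PB_m$. For $j\leq m$, let $V_j\subset Y_{\infty,\CC}$ be the common zero locus of the $gs$ with $g\in B_j$. It contains $PB_{m-j}$. Let $d_j$ be its largest local dimension at a point of $PB_{m-j}$. The $d_j$ are non-increasing and lie between $0$ and $D-1$. So $d_j=d_{\alpha j}$ for some $j\in\{n,\alpha n,\dots,\alpha^{D-1}n\}$.

Let $W$ be a component of $V_{\alpha j}$ of this dimension that meets $PB_{m-\alpha j}$. For $g\in B_{(\alpha-1)j}$, the translate $Wg$ lies in $V_j$ and meets $PB_{m-j}$. It is therefore a component of $V_j$. Now $V_j$ is cut out by sections of $\omega^k$ on $\overline Y_{3j}$. By B\'ezout's theorem, the $\omega$-degrees of its components at that level have sum at most
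\[
k^D\deg\overline Y_{3j}\leq\ell^{Cj},
\]
with $C$ independent of $\alpha$.

By Lemma \ref{stabilizer}, the stabilizer $\Delta$ of $W$ is compact. So there is a number $\delta$ such that, for every compact open $K'\subset\mc G$, the image of $W$ at level $K'$ has degree $\delta\,[\Delta:\Delta\cap K']$. Taking $K'\supset\Delta$ shows that $\delta\geq1$. The images of the $Wg$ at level $K(3j)$ correspond to the double cosets $\Delta gK(3j)$. Each has degree $\delta$ times the number of cosets of $K(3j)$ in its double coset. Their total degree is thus at least $\ell^{c(\alpha-1)j}$. This is a contradiction when $c(\alpha-1)>C$.
\end{proof}

\subsection{The auxiliary modular form}

\begin{lem}\label{sections}
For large $n$ there are an integer $k\leq Cn$ and $[K(2):UK(n)]$ linearly independent $F$-rational sections $s_i$ of $\omega^k$, invariant under $UK(n)$, such that $\log\|s_i\|_w\leq Cn^2$ for $w\in\Sigma$ and $\|s_i\|_w\leq1$ for $w\notin\Sigma$.
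\end{lem}

\begin{proof}
Let $K'$ be the intersection of the groups $gK(2)g^{-1}$ over all words $g$ in $\Omega$ of length at most $C_1n$. Its index in $K(2)$ is at most $\ell^{Cn}$. If $C_1$ is large, then $K'\subset K(n)$. To see this, take finitely many cocharacters $\nu$ of the simply connected cover with no common nonzero fixed vector in the Lie algebra. For $\kappa\in K'$, the vectors $\Ad(\nu(\ell)^{\pm2n})\log\kappa$ are bounded, and this gives $\log\kappa=O(\ell^{2n})$.

Build $K'$ from $K(2)$ by intersecting with one group $gK(2)g^{-1}$ at a time, in order of word length. Each step has index at most a constant $\beta$, and at most $Cn$ steps have index greater than one. At such a step, the new function field is generated over the old one by the ratios of the $gf_i$. It is therefore spanned by the monomials of degree $\beta$ in the $gf_i$, divided by $(gf_0)^\beta$.

Multiply together one such monomial from each of these steps. We obtain sections of $\omega^k$, with $k\leq Cn$, which span the rational sections of level $K'$ over the function field $F(Y)$. Their traces span the rational sections of level $UK(n)$, a space of dimension $[K(2):UK(n)]$ over $F(Y)$. Each trace is a sum of at most $\ell^{Cn}$ products of $k$ translates $gf_i$ with $|g|\leq Cn$. Lemma \ref{distortion} gives the bounds.
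\end{proof}

\begin{lem}\label{jets}
Let $Z\subset Y_\CC$ be a fixed equidimensional closed subvariety, and let $Z_n\subset Y_{n,\CC}$ be a union of components of its preimage. For $k\leq n^2$ and $n$ large, vanishing to order $n^3$ along $Z_n$ imposes at most $n^C\deg Z_n$ linear conditions on $H^0(\overline Y_{n,\CC},\omega^k)$.
\end{lem}

\begin{proof}
A general projection gives a finite map $\overline Y\to\mathbb P^D$. By Bertini's theorem we can choose it, together with a homogeneous polynomial $\delta$, so that $\delta$ vanishes on the branch locus and on the image of the boundary, but on the image of no component of $Z$. The ring $\bigoplus_kH^0(\overline Y_{n,\CC},\omega^k)$ is normal and finite over $\CC[x_0,\dots,x_D]$, and is \'etale where $\delta\neq0$. The derivations $\delta\,\partial/\partial x_i$ are logarithmic along $\delta=0$, so they extend to this ring.

A section vanishes to order $n^3$ along $Z_n$ if and only if its images under the ordered monomials of degree less than $n^3$ in these derivations vanish on $Z_n$. There are at most $n^{3(D+1)}$ such monomials, and they produce sections of $\omega^j$ with $j\leq Cn^3$. The restrictions to $Z_n$ of sections of $\omega^j$ span a space of dimension at most $(j+1)^D\deg Z_n$. This last bound follows by induction on the dimension, restricting to $j+1$ general hyperplane sections.
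\end{proof}

\begin{prop}\label{L3}
$H$ satisfies \textup{(L3)}.
\end{prop}

\begin{proof}
Take $p$, $T$ and $y_0=[x_0,a]$ as in Proposition \ref{special}. Let $S\subset H$ be the image of the maximal torus found there. Suppose that a nontrivial connected normal subgroup $N$ of $H$ lies in a proper connected reductive subgroup $R\supset Z_{\bG}(S)$. By Proposition \ref{L1}, $N$ is semisimple.

\emph{Step 1: the field $L$.} Write $T=\Res_{F_0/\QQ}T^s$. The group $R'=a_\ell Ra_\ell^{-1}$ contains $T^s$, so it is given by a symmetric set of roots of $T^s$. Since $T(\RR)$ is compact, every complex conjugation acts on these roots by $-1$. Hence $R'$ is defined over a totally real field. Choose $L$ containing this field and satisfying $(*)$, such that $G^s$ and $N$ are defined and split over $L_\lambda$, and such that
\[
f=[L_\lambda:\QQ_\ell]>\dim G.
\]
Choose $K^\lambda$ to contain $\iota(K_p)$. Then the generic fibre of $\mc S_\infty$ maps to $\Sh(G_L)/K^\lambda$. The image $P_0$ of $y_0$ lies in $Y_\infty$, because $y$ and $y_0$ reduce into one geometrically connected component of the special fibre of a smooth model. Enlarge $F$ so that $y_0$ is $F$-rational at level $K$ and $\Gamma_F$ acts on $P_0$ through $K(2)$. By the reciprocity law, this action is through $R(L_\lambda)$. Let $v\mid p$ be the place of $F$ given by our embedding of $\Qb$.

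\emph{Step 2: counting conditions.} Let $X_{R'}$ be the $R'(L\otimes\RR)$-orbit of $\iota(x_0)$. The points $[x,ra]$, with $x\in X_{R'}$ and $r\in R'(L\otimes\A_f)$, form at each finite level a finite union of special subvarieties of the same dimension. Let $Z_n$ be the part that lies in $Y_n$. It contains the image of the set $P_0\cdot(R(L_\lambda)\cap\mc G)$, and
\[
\deg Z_n\leq C\,[R(L_\lambda)\cap K(2):R(L_\lambda)\cap K(n)]\leq C\ell^{nf\dim R}.
\]
Let $\mc A$ be the $F$-span of the sections $s_1,\dots,s_r$ of Lemma \ref{sections}. Since $\dim U\leq\dim G<f$ and $\dim R<\dim G^s$, we have
\[
r\geq c\,\ell^{\,n(f\dim G^s-\dim G)}\geq c\,\ell^{\,n}\cdot\ell^{\,nf\dim R}.
\]
The set $P_0\cdot(R(L_\lambda)\cap\mc G)$ is Galois-stable. So vanishing to order $n^3$ on it defines an $F$-subspace $\mc A_0\subset\mc A$. By Lemma \ref{jets}, its codimension $r_0$ is at most $n^C\ell^{nf\dim R}$.

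\emph{Step 3: the pigeonhole principle.} The $s_i$ generate a $\ZZ_p$-submodule of $(\mc A/\mc A_0)\otimes F_v$ of rank at most $r_0[F_v:\QQ_p]$. For large $n$ we have $2^r>p^{n^3r_0[F_v:\QQ_p]}$. So two subset sums of the $s_i$ are congruent modulo $p^{n^3}$ in this module. Their difference is a nonzero section $s\in\mc A$. It satisfies the bounds of Lemma \ref{sections}, and
\[
s=s'+p^{n^3}s'',\qquad s'\in\mc A_0\otimes F_v,\quad s''\in\textstyle\sum_i\ZZ_ps_i.
\]

\emph{Step 4: the estimate at $v$.} Let $A$ be as in Proposition \ref{zero}, and let $g\in B_{An}$. Let $\mc O$ be the completed strict henselization of $\mc O_{F_v}$. We work on the component of $\mc S_\infty\otimes\mc O$ that contains the $\mc O$-points $y$ and $y_0$. At one fixed finite level, extend $\iota^*\omega$ to a line bundle $\mc L$ on the model in such a way that the $\iota^*f_i$ are regular. A section of $\omega^k$ of $v$-norm at most one then pulls back to a regular section of $\mc L^k$.

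By Lemma \ref{distortion}, there is an integer $0\leq e\leq Cn^2$ such that $p^e\iota^*(gs)$ and $p^e\iota^*(gs'')$ are regular at some finite level. Then so is $p^e\iota^*(gs')$. As $g\in R(L_\lambda)$, this last section vanishes to order $n^3$ at $y_0$ in the generic fibre. By smoothness it lies in the $n^3$-th power of the ideal of the $\mc O$-point $y_0$. Hence $p^e\iota^*(gs)$ has order at least $n^3$ at the reduction of $y_0$.

Apply Lemma \ref{izumi} along the chain of Proposition \ref{special}. The constants do not depend on the level, so the order at the reduction of $y$ is at least $cn^3-Cn$. Evaluating at $y$ and using Lemma \ref{distortion} again, we get
\begin{equation}\label{small}
\log\|s(Pg)\|_v\leq-cn^3+Cn^2\qquad\text{for all }g\in B_{An}.
\end{equation}

\emph{Step 5: the product formula.} A Galois conjugate of $Pg$ has the form $Pug=P(ugu^{-1})u$ with $u\in U$. The function $\|s(\cdot)\|_v$ is $U$-invariant. Since $N$ is normal in $H$, we have $ugu^{-1}\in B_{An}$. So \eqref{small} holds for every conjugate of $Pg$. If $s(Pg)\neq0$, the product formula gives
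\[
-k\,h(Pg)=\sum_w\frac{[F_w:\QQ_w]}{[F:\QQ]}\int_{\Gamma_F}\log\|s(\sigma(Pg))\|_w\,d\sigma\leq-cn^3+Cn^2.
\]
The left side is at least $-Cn^2$, so this is impossible for large $n$. Thus $s$ vanishes on $PB_{An}$, contrary to Proposition \ref{zero}.
\end{proof}

So $H$ is large. One hypothesis of Proposition \ref{conjugate} remains to be checked.

\begin{lem}\label{typeA}
If $\bG=\mr{PGL}(V)$ with $\dim V=2d>2$, then $H\neq\mr{PSp}(V)$.
\end{lem}

\begin{proof}
Suppose otherwise. Then the weights on $V$ of a maximal Frobenius torus are symmetric under negation. The conjugacy class of this torus is $\QQ$-rational, so the same holds in every simple factor of $G_{\Qb_\ell}$. By Theorem \ref{HT} it then holds for every component of $\mu_X$. Thus at each real place of $F_0$, the simply connected cover $\widetilde G^s$ is either compact or isomorphic to $\mr{SU}(d,d)$.

We use Deligne's construction \cite[2.3.10]{De79}. Let $V_0$ be an $F_0$-representation of $\widetilde G^s$ that is geometrically a multiple of $V\oplus V^\vee$. Let $E/F_0$ be a CM quadratic extension, and put $V_1=V_0\otimes_{F_0}E$. Define a complex structure on $V_1\otimes_\QQ\RR$ as follows. At a noncompact place use the element $\mr{diag}(i,-i)\in\mr{SU}(d,d)$ determined by $y$. At a compact place use a square root of $-1$ in the completion of $E$.

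This Hodge structure factors through the group generated by $\Res_{F_0/\QQ}\widetilde G^s$, the norm one torus of $E/F_0$, and the scalars. It induces a Cartan involution modulo scalars, so it is polarizable. It is therefore the homology of an abelian variety, which corresponds to a point above $y$ on a Shimura variety of Hodge type and is defined over a number field. For an embedding $\tau\colon E\to\Qb_\ell$ over $F_0$, both $V\otimes\tau$ and $V^\vee\otimes\tau$ occur in $V_1\otimes\Qb_\ell$. They are isomorphic under the connected $\ell$-adic monodromy group, but not under the Mumford--Tate group. By Faltings's theorem \cite{Fa} these two groups have the same commutant, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Now let $(G,X)$ and $y=[x,a]$ be arbitrary. Translating by $a^{-1}$ conjugates $\rho_y$ and moves $y$ into the Shimura subvariety attached to $M$. So $H_\ell\subset M_{\QQ_\ell}$. The image of $y$ is Hodge generic in the Shimura variety of each $\QQ$-simple factor of $M^{\mr{ad}}$. By (L2) and Propositions \ref{L1} and \ref{L3}, the image of $H_\ell$ in each simple factor of $M^{\mr{ad}}_{\Qb_\ell}$ is large. By Proposition \ref{classify} it is simple. In particular the image $H_\ell'$ of $H_\ell$ in $M^{\mr{ad}}$ is semisimple.

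By the reciprocity law, the representation with values in the torus $M/M^{\mr{der}}$ is given on an open subgroup of the $\ell$-adic units by the reflex norm. The reflex norm is surjective, because $M$ is the Mumford--Tate group. So $H_\ell$ maps onto this torus. A torus and a semisimple group have no nontrivial common quotient. Hence $H_\ell$ is the identity component of the preimage of $H'_\ell$ in $M_{\QQ_\ell}$. This proves (2).

For (1), choose a place whose Frobenius tori in $H'_\ell$ and $H'_{\ell'}$ are maximal (Remark \ref{tori}). By Theorem \ref{compat}, these tori are conjugate in $M^{\mr{ad}}(\CC)$, for any embeddings of $\QQ_\ell$ and $\QQ_{\ell'}$. Proposition \ref{conjugate} and Lemma \ref{typeA} show that $H'_{\ell,\CC}$ and $H'_{\ell',\CC}$ are conjugate. Taking preimages in $M_\CC$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{av}]
Part (1) is Theorem \ref{main} for the Siegel datum.

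In (2), the derived groups of both $M$ and $H_\ell$ act irreducibly on $V=H_1(A,\Qb_\ell)$, the latter by \cite{Fa}. Write $V=V_1\otimes\dots\otimes V_r$ according to the simple factors of $M$. The Hodge cocharacter is noncentral on exactly one $V_i$, where it has two weights, and its Galois conjugates normally generate $M$. So the $V_i$ are permuted transitively by Galois conjugation. They have a common dimension $m$ and a common sign. As $V$ is symplectic, they are symplectic and $r$ is odd.

By Theorem \ref{main}(2), the derived group of $H_\ell$ acts on each $V_i$ through a simple group. By Theorem \ref{HT} this pair is in \eqref{list}. Apart from $(C_n,\mr{std})$, the symplectic pairs in that list have the dimensions $m$ that we excluded. So the derived group of $H_\ell$ maps onto each $\mr{Sp}(V_i)$. No simple factor acts on two of the $V_i$, since $V$ is irreducible. Therefore $H_\ell=M_{\QQ_\ell}$.
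\end{proof}

\begin{rmk}\label{limits}
By Proposition \ref{classify}, the Mumford--Tate conjecture for $y$ can now fail in only two ways. Either some projection of $H_\ell$ is one of the proper simple subgroups in cases (a) and (b), or one simple factor of $H_\ell$ maps diagonally into several factors of $M$. In both situations $H_\ell$ has smaller rank than $M$, and it has a positive-dimensional family of conjugates containing the same Frobenius torus. Our argument needs a subgroup defined over a number field in the rational structure given by $y_0$. This is automatic for subgroups containing $T$, but we do not know how to prove it for the members of such a family. The theorem does show that any failure would occur in the same way at every prime.
\end{rmk}

\end{document}
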